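\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newtheorem*{Question*}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\sym{\mathcal{S}^n}
\newcommand\eps{\varepsilon}
\newcommand\op{\mathrm{op}}
\newcommand\scp[1]{\langle #1\rangle}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\dist{dist}
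\DeclareMathOperator\pol{pol}
\DeclareMathOperator\ml{mlt}
\DeclareMathOperator\gcr{gcr}

\begin{document}
\title[Phase transitions on random graphs]{Sharp Phase Transitions for Maximum Likelihood Estimation and Matrix Completion on Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many observations are needed before the maximum likelihood estimator exists in the Gaussian graphical model of a random graph $G(n,p)$. For $\alpha n$ observations of independent Gaussian variables, the probability of existence tends to one or to zero according as $p$ lies below or above an explicit curve $\delta(\alpha)$. For small $p$, this is one third of the number of observations predicted by the dimension count for the generic completion rank. The same method gives the exact phase transition for low rank matrix completion by nuclear norm minimization when the rank is proportional to the dimension: randomly chosen entries have the same threshold as Gaussian linear measurements.
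\end{abstract}

\maketitle

\section*{Introduction}
Gaussian graphical models are often fitted to fewer observations than there are variables, and then the maximum likelihood estimator need not exist. How many observations are enough? This question goes back to Dempster \cite{Dem}. Most work on it concerns the \emph{maximum likelihood threshold} $\ml(G)$ of the graph $G$, which guarantees existence with probability exactly one, and its algebraic upper bound, the \emph{generic completion rank} $\gcr(G)$, see \cite{Buhl,Uhl,GS,BS,BDG} and the survey \cite{Ber}. Blekherman and Sinn \cite{BS} showed that positive semidefiniteness can make the first number much smaller than the second.

Both invariants take into account data that are very unlikely to occur. A statistician would also like to know when the estimator actually appears. For logistic regression, this is answered by the phase transition of Cand\`es and Sur \cite{CS}. For graphical models, the probability of existence has been computed in special cases such as cycles \cite{Buhl}, see also \cite{Uhl}.

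In this paper, we locate the phase transition for random graphs. Since existence of the estimator is a matrix completion problem, our method also applies to non-symmetric matrices. There it identifies the exact number of random entries from which nuclear norm minimization recovers a low rank matrix.

\vspace{1em}
\noindent\textbf{Main Results.}
Let $G$ be a graph on $n$ vertices and let $S$ be the sample covariance matrix of $r$ observations. A \emph{completion} of $S$ is a symmetric matrix that agrees with $S$ on the diagonal and on the edges of $G$. The maximum likelihood estimator exists if and only if $S$ has a positive definite completion \cite{Dem}. Write $x_+=\max(x,0)$ and $x_-=\max(-x,0)$, and set
\begin{equation}\label{eq:delta}
\delta(\alpha)=\min_{s\ge0}\left\{2\alpha-\alpha^2+\alpha s^2+(1-\alpha)\int_{-2}^2\left(\sqrt{1-\alpha}\,x-s\right)_+^2\frac{\sqrt{4-x^2}}{2\pi}\,dx\right\}.
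\end{equation}
An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$.

\begin{Thm*}[Theorem~\ref{thm:mle}]
Let $G=G(n,p)$ and take $r\sim\alpha n$ observations from a Gaussian distribution with diagonal covariance. If $p<\delta(\alpha)$, the maximum likelihood estimator exists with high probability. If $p>\delta(\alpha)$, then with high probability it does not exist, and $S$ is even its own only positive semidefinite completion.
\end{Thm*}

The dimension count \cite[Theorem~1.3]{BS} gives $\gcr(G)\ge(1-\sqrt{1-p}-o(1))n$ with high probability. So for typical data, the gap between convex and algebraic completion found by Blekherman and Sinn occurs on almost all graphs.

\begin{Cor*}[Corollary~\ref{cor:third}]
With high probability, the estimator first exists after $(\delta^{-1}(p)+o(1))n$ observations. The ratio of $\delta^{-1}(p)$ to $1-\sqrt{1-p}$ is less than $1$, and it tends to $1/3$ as $p\to0$.
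\end{Cor*}

For $p=1/2$ the two numbers are about $0.19n$ and $0.29n$. These statements concern existence with high probability. They do not determine $\ml(G)$.

In the non-symmetric problem, we see each entry of an $n_1\times n_2$ matrix $M$ of rank $r$ with probability $p$, and we look for the completion of least nuclear norm. Let $\mu$ be the Marchenko--Pastur law with mean $1$ and ratio $\beta(1-\rho)/(1-\beta\rho)$, and set
\begin{equation}\label{eq:delta2}
\delta(\rho,\beta)=\min_{\tau\ge0}\left\{\rho+\beta\rho-\beta\rho^2+(1-\beta\rho)\left(\rho\tau^2+(1-\rho)\int(\sqrt x-\tau)_+^2\,d\mu(x)\right)\right\}.
\end{equation}

\begin{Thm*}[Theorem~\ref{thm:nuclear}]
Let $n_1\sim\beta n_2$ and $r\sim\rho n_1$, and let $M$ have uniformly random singular vectors. With high probability, nuclear norm minimization recovers $M$ exactly if $p>\delta(\rho,\beta)$ and fails if $p<\delta(\rho,\beta)$.
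\end{Thm*}

The recovery theorems of Cand\`es and Recht \cite{CR} and their improvements \cite{CT,Gro,DC} determine the number of entries up to constants and logarithmic factors. The curves \eqref{eq:delta} and \eqref{eq:delta2} are known. They are the thresholds for recovery from \emph{Gaussian} linear measurements, see \cite{OH,DGM,ALMT}, and they can be derived from Gordon's theorem \cite{Gor} or from integral geometry. Experiments going back to \cite{RFP,CR} suggested that sampled entries behave in the same way. As far as we know, this has not been proved. The universality theorems of \cite{BLM,OT} need measurement matrices with independent entries, and \cite{DLS} treats nonlinearities that act coordinate by coordinate.

Our main tool is Theorem~\ref{thm:escape}, a version of Gordon's criterion in which the uniformly random subspace is replaced by a random \emph{coordinate} subspace. We impose the coordinate constraints gradually and show that each costs at most one unit of statistical dimension, in the sense of \cite{ALMT}. This uses the leave-one-out method, compare \cite{EK}, and an interpolation whose parameter is chosen along the way, compare \cite{BM}. The result is an approximate solution. To pass to exact statements, we use concentration of Stein kernels as in \cite{Cha}, Rademacher averages of the nuclear norm ball as in \cite{SS}, leverage scores as in \cite{CLM}, and Kashin's theorem \cite{Kas}.

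The proof needs the distribution of the data to be invariant under sign changes and permutations of the variables. This leaves the following problem.

\begin{Question*}
Where is the phase transition when the observations come from a distribution in the graphical model whose covariance is not diagonal?
\end{Question*}

\section{Convex Sets and Random Coordinate Subspaces}\label{sec:general}
We treat both problems at once. Let $\Gamma$ be one of the following graphs on $n$ vertices:
\begin{compactitem}
\item $\Gamma=K_n$, and $r/n\to\alpha\in(0,1)$;
\item $\Gamma=K_{n_1,n_2}$, where $n_1/n_2\to\beta\in(0,1]$ and $r/n_1\to\rho\in(0,1)$.
\end{compactitem}
Let $N$ be the number of edges of $\Gamma$. The letters $e$ and $f$ always denote edges of $\Gamma$. A \emph{random edge set of density $q$} contains each edge independently with probability $q$, where $q\in(0,1)$ is a constant.

On the space $\sym$ of real symmetric matrices we use $\scp{A,B}=\tr(AB)$, the Frobenius norm $\|\cdot\|$, the operator norm $\|\cdot\|_\op$ and the nuclear norm $\|\cdot\|_*$. Functions are applied to symmetric matrices through their eigenvalues. For $e=\{i,j\}$, let $E_e$ have $1/\sqrt2$ in positions $(i,j)$ and $(j,i)$ and zeros elsewhere. Write $X_e=\scp{X,E_e}$ and $\|X\|_1=\sum_e|X_e|$. The $E_e$ are an orthonormal basis of a subspace $\cE\subset\sym$.

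We use two standard facts about a vector $z$ of independent $N(0,1/n)$ variables. If $h$ is $\ell$-Lipschitz, then
\begin{equation}\label{eq:conc}
\|h(z)-\E h(z)\|_{L^k}\le C_k\,\ell\,n^{-1/2}.
\end{equation}
For a uniform point of the unit cube the same holds with the bound $C_k\ell$, see \cite[Chapter~5]{Ver}. Secondly, if $z'$ is an independent copy of $z$, then
\begin{equation}\label{eq:cov}
\operatorname{Cov}(h,H)=\frac1n\E\scp{\nabla H,v},\qquad v(z)=\int_0^1\E_{z'}\nabla h\left(\tau z+\sqrt{1-\tau^2}\,z'\right)d\tau,
\end{equation}
for $C^1$ functions $h,H$ whose gradients grow at most polynomially, see \cite{Cha}.

Put $K=n^\kappa$ for a small constant $\kappa>0$. We write $x\lesssim y$ if $x\le K^Cy$ for all large $n$, where $C$ depends neither on $\kappa$ nor on the order $k$ of a moment. Only finitely many such exponents occur in the proofs of the main theorems. We fix $\kappa$ so small that $K^Cn^{-1/2}\le1/K$ for all of them.

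\begin{Def}
A smooth map between Euclidean spaces is \emph{tame} if its first and second derivatives, as multilinear maps, have norm $\lesssim1$ everywhere.
\end{Def}

\begin{Lem}\label{lem:tame}
Sums and compositions of tame maps are tame, and so are products of tame matrix-valued maps of operator norm $\lesssim1$. If $\phi\colon\R\to\R$ is tame, then $X\mapsto\phi(X)$ is tame on $\sym$.
\end{Lem}

\begin{proof}
The first claims follow from the chain and product rules. In an eigenbasis of $X$, the derivatives of $X\mapsto\phi(X)$ in the directions $A,B$ have entries
\[
\phi[x_i,x_j]A_{ij}\qquad\text{and}\qquad\sum_k\phi[x_i,x_k,x_j](A_{ik}B_{kj}+B_{ik}A_{kj}),
\]
where the brackets are divided differences at the eigenvalues. So their Frobenius norms are at most $\sup|\phi'|\,\|A\|$ and $\sup|\phi''|\,\|A\|\|B\|$.
\end{proof}

Let $P$ be an $n\times r$ matrix with independent $N(0,1/n)$ entries, independent of all random edge sets. In the bipartite case, split its rows into blocks $P_1$ and $P_2$. For a suitable constant $c_0>0$, the event $\cA$ that all singular values of $P$, respectively of $P_1$ and $P_2$, exceed $c_0$ fails with exponentially small probability.

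Fix a smooth odd function with values in $[-1,1]$ that equals $1$ on $[c_0,\infty)$. Let $\pol(B)$ be the result of applying it to the singular values of $B$. This map is tame, by Lemma~\ref{lem:tame} applied to the \emph{dilation} $\left(\begin{smallmatrix}0&B\\B^t&0\end{smallmatrix}\right)$. Set
\[
\Pi=I-\pol(P)\pol(P)^t,\qquad\text{respectively}\qquad\Pi=\bigoplus_{i=1,2}\left(I-\pol(P_i)\pol(P_i)^t\right).
\]
Then $\Pi$ is a tame function of $P$ and $0\preceq\Pi\preceq I$. On $\cA$, it is the orthogonal projection onto $\ker P^t$, respectively $\ker P_1^t\oplus\ker P_2^t$.

The words \emph{invariant} and \emph{equivariant} refer to the group of signed permutation matrices, which must preserve the two color classes in the bipartite case. It acts on $P$ from the left and on $\sym$ by conjugation, and it is transitive on edges.

\begin{Def}
A \emph{penalty} is a smooth invariant function $\Phi(U,P)\ge0$ of $U\in\cE$ and $P$ that is convex in $U$, such that $\Phi(0,\cdot)$ is bounded and $\nabla_U\Phi$ is tame in $(U,P)$.
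\end{Def}

We associate a random optimization problem with a penalty $\Phi$. Let $g_0\in\cE$ have independent $N(0,1/n)$ coordinates, and put $g=nN^{-1/2}g_0$, so that $\E\|g\|^2=n$. Write $z=(P,g_0)$. Let $\lambda=K(2+\sup\|\nabla_U^2\Phi\|_\op)$, so that $\lambda\lesssim1$. Take independent uniform variables $u_f\in[0,1]$, and for $t\in[\lambda^{-2},1]$ define weights
\begin{equation}\label{eq:weights}
w_f=\min\{\lambda,\lambda^3(t-u_f)_+\}.
\end{equation}
Thus $w_f=\lambda$ with probability $t-\lambda^{-2}$, $w_f=0$ with probability $1-t$, and otherwise $w_f$ is uniform on $(0,\lambda)$. For $a\in[0,1]$ and a constant $\nu\in(0,1)$, let $U=U(z,w)$ be the maximizer over $\cE$ of
\begin{equation}\label{eq:program}
J(U)=\scp{g,U}-\frac{a+\nu}2\|U\|^2-\Phi(U,P)-\frac12\sum_fw_fU_f^2.
\end{equation}

\begin{Thm}\label{thm:escape}
Let $\Phi$ be a penalty and $q\in(0,1)$. Suppose that there is a random $U^*\in\cE$, independent of the $u_f$, such that
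\[
\limsup_{n\to\infty}\frac1n\E\|g-U^*\|^2<q\qquad\text{and}\qquad\E\,\Phi(U^*,P)=o(n).
\]
Let $t=1-q+\lambda^{-2}$, so that $Q=\{f\colon w_f<\lambda\}$ is a random edge set of density $q$. Then there are a constant $\nu$ and a number $a\in[0,1]$ for which the maximizer of \eqref{eq:program} satisfies
\[
\E\,\Phi(U,P)=O(n)\qquad\text{and}\qquad\E\sum_{f\notin Q}U_f^2=O(n/K).
\]
\end{Thm}

Before the proof, we show that all coordinates of $U$ respond to a perturbation in the same way. Consider the operator
\[
\cR=\left((a+\nu)I+\nabla_U^2\Phi(U,P)+\diag(w)\right)^{-1}
\]
on $\cE$, with entries $\cR_{ef}=\scp{E_e,\cR E_f}$. Its norm is at most $1/\nu$. Differentiating the equation $\nabla J(U)=0$ gives
\begin{equation}\label{eq:der}
\frac{\partial U}{\partial g}=\cR\qquad\text{and}\qquad\frac{\partial U}{\partial w_f}=-U_f\,\cR E_f.
\end{equation}
It also shows that $U$ is tame in $z$ and that $\cR$, with the operator norm, has Lipschitz constant $\lesssim1$ in $z$. These bounds, and the ones below, are uniform in $a$, $t$ and $w\in[0,\lambda]^N$.

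\begin{Lem}\label{lem:response}
\begin{compactenum}[(a)]
\item For fixed $w$ and $e\ne f$, the $L^k$ norms of $U_f$ and $\cR_{ef}$ are $\lesssim n^{-1/2}$.
\item Conditionally on $w_e=0$, we have $\|\cR_{ee}-\chi\|_{L^k}\lesssim n^{-1/2}$, where $\chi=\E[\cR_{ee}\mid w_e=0]$.
\end{compactenum}
\end{Lem}

\begin{proof}
A sign change at one vertex preserves the law of $z$ and the weighted sum in \eqref{eq:program}. It reverses the sign of $U_f$ if the vertex lies in $f$, and the sign of $\cR_{ef}$ if the vertex lies in exactly one of $e$ and $f$. So both have mean zero for fixed $w$, and (a) follows from \eqref{eq:conc}.

By \eqref{eq:conc}, it suffices to prove (b) with $m(w)=\E_z\cR_{ee}$ in place of $\cR_{ee}$. By \eqref{eq:der},
\[
\frac{\partial\cR_{ee}}{\partial w_f}=-\cR_{ef}^2+U_f(\cR b)_f,\qquad b=\nabla_U^3\Phi[\cR E_e,\cR E_e,\cdot\,],
\]
and $\|b\|\lesssim1$. Therefore, by (a) and the Cauchy--Schwarz inequality,
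\[
\sum_{f\ne e}\left(\frac{\partial m}{\partial w_f}\right)^2\le2\max_{f\ne e}\E_z\cR_{ef}^2\cdot\E_z\|\cR E_e\|^2+2\max_f\E_zU_f^2\cdot\E_z\|\cR b\|^2\lesssim\frac1n.
\]
Each $w_f$ is a $\lambda^3$-Lipschitz function of $u_f$. So $m$ has Lipschitz constant $\lesssim n^{-1/2}$ in $(u_f)_{f\ne e}$, and concentration on the cube gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
We let $t$ run from $t_0=\lambda^{-2}$ to $t_1=1-q+\lambda^{-2}$ and follow
\[
F(t,a)=\E\max J\qquad\text{and}\qquad W(t)=\max_{0\le a\le1}aF(t,a).
\]
Choose $\gamma>0$ with $\E\|g-U^*\|^2\le(q-4\gamma)n$ for large $n$, and let $\nu=\gamma/4$. We have $\E\|U^*\|^2\le4n$, and $\E w_f\le1/\lambda$ at time $t_0$. Evaluating $J$ at $U^*$ with $a=1$ gives
\begin{equation}\label{eq:start}
W(t_0)\ge(1-q+2\gamma)\,n/2.
\end{equation}

Next we bound the cost of one constraint. By the law of the weights and by symmetry,
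\[
\partial_tF=N\left(\E[\max J\mid w_e=\lambda]-\E[\max J\mid w_e=0]\right).
\]
Suppose that $w_e=0$. Then $\cR_{ee}\ge1/(\cR^{-1})_{ee}\ge K/\lambda$. The $e$th coordinate of
\[
U'=U-(U_e/\cR_{ee})\,\cR E_e
\]
vanishes, so $J(U')$ does not change when $w_e$ is raised to $\lambda$. Taylor's formula at the maximizer gives $J(U')\ge J(U)-U_e^2/(2\cR_{ee})-K^C|U_e|^3$. Write $\xi=\E[U_e^2\mid w_e=0]$. By Lemma~\ref{lem:response},
\begin{equation}\label{eq:cost}
\partial_tF\ge-\frac{N\xi}{2\chi}-NK^{C}n^{-3/2}=-\frac{N\xi}{2\chi}-o(n).
\end{equation}

We now compare $\xi$ with $\chi$. On the one hand, $\E\|U\|^2\ge N(1-t)\xi$. On the other hand, $\cR_{ff}\le1/(\nu+w_f)$ and $\chi\ge K/\lambda$. So Gaussian integration by parts and \eqref{eq:der} give
\[
\E\scp{g,U}=\frac nN\E\tr\cR\le n\left((1-t)\chi+\frac1{\nu\lambda^2}+\frac1\lambda\right)=(1+o(1))\,n(1-t)\chi.
\]
Suppose that $W(t)>0$ and that $a$ attains the maximum in $W(t)$. Then $a>0$, so $\partial_a(aF)\ge0$. Since $\partial_aF=-\frac12\E\|U\|^2$ and $\Phi\ge0$, we get
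\[
\frac a2\E\|U\|^2\le F\le\E\scp{g,U}-\frac a2\E\|U\|^2.
\]
Combining these inequalities yields $aN\xi\le(1+o(1))n\chi$. By \eqref{eq:cost}, the lower right derivative of the continuous function $W$ at $t$ is at least
\[
a\,\partial_tF\ge-(1+o(1))\,n/2.
\]
This holds uniformly on $[t_0,t_1]$ as long as $W$ is positive. With \eqref{eq:start}, it follows that $W(t_1)>0$. So $F(t_1,a)>0$ for some $a$, and therefore
\[
\E\,\Phi(U,P)+\frac\lambda2\E\sum_{f\notin Q}U_f^2\le\E\left[\scp{g,U}-\frac\nu2\|U\|^2\right]\le\frac n{2\nu}.\qedhere
\]
\end{proof}

Theorem~\ref{thm:escape} controls the error in mean square. The next lemma shows that no single entry is much larger than the average.

\begin{Lem}\label{lem:entries}
Let $\Delta(U,P)\in\sym$ be tame and equivariant, and let $h=\Delta(U,P)_e$, where $U$ is the maximizer of \eqref{eq:program}. Conditionally on $w_e=\lambda$, we have for every fixed integer $k\ge1$
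\[
\|h\|_{L^{2k}}^2\le2k\,\E h^2+K^Cn^{-3/2}.
\]
\end{Lem}

\begin{proof}
For fixed $w$, the function $h$ is tame in $z$ and has mean zero by sign symmetry. Let $v$ be the vector field in \eqref{eq:cov}. Its length and Lipschitz constant are $\lesssim1$. Put $T=\scp{\nabla h,v}$. Then \eqref{eq:cov} gives $\E_zT=n\E_zh^2$ and $n\E h^{2k}=(2k-1)\E[h^{2k-2}T]$. By H\"older's inequality,
\[
n\|h\|_{L^{2k}}^2\le(2k-1)\|T\|_{L^k}.
\]
It remains to show that $\|T-\E T\|_{L^k}\lesssim n^{-1/2}$. The Lipschitz constant of $T$ in $z$ is $\lesssim1$. So, as in Lemma~\ref{lem:response}, it suffices to prove $\sum_{f\ne e}(\partial m/\partial w_f)^2\lesssim1/n$ for $m(w)=n\E_zh^2$.

Let $y=\cR\,\nabla_U\Delta_e\in\cE$. Its length and its Lipschitz constant in $z$ are $\lesssim1$. By \eqref{eq:der}, $\partial h/\partial w_f=-U_fy_f$. Write $D_v$ for the derivative in $z$ in the direction $v$. Then \eqref{eq:cov} gives
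\[
\frac{\partial m}{\partial w_f}=-2n\,\E_z[h\,U_fy_f]=-2\,\E_z\left[(D_vU)_f\,y_f+U_f\,(D_vy)_f\right].
\]
The function $(D_vU)_f=\scp{\nabla U_f,v}$ has Lipschitz constant $\lesssim1$. A sign change at a vertex in exactly one of $e$ and $f$ reverses its sign. Hence $\E_z(D_vU)_f^2\lesssim1/n$ for $f\ne e$, and
\[
\sum_{f\ne e}\left(\frac{\partial m}{\partial w_f}\right)^2\le8\max_{f\ne e}\E_z(D_vU)_f^2\cdot\E_z\|y\|^2+8\max_f\E_zU_f^2\cdot\E_z\|D_vy\|^2\lesssim\frac1n.\qedhere
\]
\end{proof}

We penalize negative eigenvalues with a smooth convex function $\varphi$ that vanishes on $[0,\infty)$ and satisfies $0\le\varphi''\le2$, $\varphi''=2$ on $(-\infty,-1/K]$, and $|\varphi'''|=O(K)$. Then $\varphi'$ is tame and
\begin{equation}\label{eq:phi}
\varphi(x)\le x_-^2\le2\varphi(x)+2K^{-2}.
\end{equation}

\begin{Cor}\label{cor:interval}
Let $A=A(P)\in\sym$ be tame and equivariant with $\|A\|_\op=O(1)$, let $R>0$ be a constant, and set
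\[
\cK(A,R)=\{A+X\colon0\preceq X\preceq R\Pi\}.
\]
Suppose that a random $U^*\in\cE$ satisfies $\limsup\frac1n\E\|g-U^*\|^2<q$ and $\E\dist(U^*,\cK(A,R))^2=O(1)$. Let $Q$ be a random edge set of density $q$. Then with high probability there is $\Delta\in\cK(A,R)$ with
\[
|\Delta_e|\le n^{-1/2}K^{-1/8}\qquad\text{for all }e\notin Q.
\]
\end{Cor}

\begin{proof}
Write $X=U-A$ and $\Phi=K\tr\varphi(X)+K\tr\varphi(R\Pi-X)$. This is a penalty by Lemma~\ref{lem:tame}, and $\Phi\le2K\dist(U,\cK(A,R))^2$. So Theorem~\ref{thm:escape} applies. For its maximizer, \eqref{eq:phi} gives $\E d^2=O(n/K)$, where
\[
d^2=\|X_-\|^2+\|(R\Pi-X)_-\|^2.
\]
Let $\bar X$ arise from $X$ by truncating the eigenvalues to $[0,R]$. Since $X-RI\preceq X-R\Pi$, we have $\|X-\bar X\|\le d$. On $\cA$, it follows that
\[
\scp{I-\Pi,\bar X}\le\scp{I-\Pi,X-R\Pi}+\sqrt n\,d\le2\sqrt n\,d,
\]
and hence $\|\bar X-\Pi\bar X\Pi\|^2\le2\|\bar X(I-\Pi)\|^2\le4R\sqrt n\,d$.

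Let $\vartheta\colon\R\to[0,R]$ be a tame function within $1/K$ of the truncation, and put $\Delta=A+\Pi\vartheta(X)\Pi$. This is a tame equivariant map into $\cK(A,R)$, and we have shown that $\E[\|\Delta-U\|^21_\cA]=O(nK^{-1/2})$. Since $\|\Delta\|_\op=O(1)$, the complement of $\cA$ is negligible, so $\E\sum_{f\notin Q}\Delta_f^2=O(nK^{-1/2})$. By symmetry, $\E[\Delta_e^2\mid e\notin Q]=O(n^{-1}K^{-1/2})$.

By Lemma~\ref{lem:entries} and Markov's inequality, a given $e\notin Q$ violates the claimed bound with probability $O(K^{-k/4})$. Take $k>12/\kappa$ and sum over $e$.
\end{proof}

The bound in Corollary~\ref{cor:interval} will be paired with a bound on $\|\cdot\|_1$.

\begin{Lem}\label{lem:contraction}
Let $\cL\colon\sym\to\cE$ be a fixed linear map of norm at most $\Lambda$, and let $Q$ be a random edge set of density $q$. With probability $1-O((\log n)^{-1/2})$, every $X$ for which $\cL X$ vanishes on $Q$ satisfies
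\[
\|\cL X\|_1\le\Lambda\sqrt{n\log n}\,\|X\|_*.
\]
\end{Lem}

\begin{proof}
Let $\sigma\in\cE$ have independent random signs as coordinates. By symmetrization and the contraction principle \cite[Theorem~4.12]{LT},
\[
\E\sup_{\|X\|_*\le1}\sum_f(q-1_Q(f))\,|(\cL X)_f|\le4\,\E\sup_{\|X\|_*\le1}\scp{\sigma,\cL X}=4\,\E\|\cL^*\sigma\|_\op.
\]
For a unit vector $x$, the variable $x^t(\cL^*\sigma)x=\scp{\sigma,\cL(xx^t)}$ is subgaussian with parameter $\Lambda$. A union bound over a $1/4$-net of the sphere gives $\E\|\cL^*\sigma\|_\op=O(\Lambda\sqrt n)$. If $\cL X$ vanishes on $Q$, the sum on the left is $q\|\cL X\|_1$. Now apply Markov's inequality.
\end{proof}

Let $\theta=2\alpha-\alpha^2$ if $\Gamma$ is complete and $\theta=\rho+\beta\rho-\beta\rho^2$ if $\Gamma$ is bipartite. This is the limit of the dimension of the variety of matrices of rank $r$, divided by $N$.

\begin{Prop}\label{prop:l1}
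Let $G$ be a random edge set of density $p>\theta$. With high probability, every $Y\in\cE$ that vanishes on $G$ satisfies
\[
\|Y\|_1\le\sqrt n\,(\log n)^3\,\|\Pi Y\Pi\|_*.
\]
\end{Prop}

\begin{proof}
Write $G$ as a union of independent random edge sets $G_1,G_2,G_3$ of densities $p_1>\theta$ and $p_2,p_3>0$. In this proof, let $\lambda=(\log n)^2$. Take the weights \eqref{eq:weights} with $t=p_1$, coupled so that their support is $G_1$. Define operators on $\cE$ by
\[
\scp{Y,\cQ Y}=\|\Pi Y\Pi\|^2\qquad\text{and}\qquad\cR=(I+\lambda^2\cQ+\diag(w))^{-1}.
\]
We have $0\preceq\cQ\preceq I$. On $\cA$,
\[
\tr\cQ=\sum_{\{i,j\}\in\Gamma}(\Pi_{ii}\Pi_{jj}+\Pi_{ij}^2)=(1-\theta+o(1))N.
\]

We first bound the diagonal of $\cR$. Let $\chi_e$ be the value of $\cR_{ee}$ after setting $w_e=0$, so that $\cR_{ee}=\chi_e/(1+w_e\chi_e)$. The operator $\cR$ is equivariant and has Lipschitz constant $\lesssim1$ in $P$, and $\partial\cR_{ee}/\partial w_f=-\cR_{ef}^2$. So the proof of Lemma~\ref{lem:response}, with $b=0$, shows that $\|\chi_e-\chi\|_{L^k}\lesssim n^{-1/2}$ for $\chi=\E\chi_e$. Since $\cR\succeq(1+\lambda+\lambda^2)^{-1}I$, we have on $\cA$
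\[
\sum_fw_f\cR_{ff}=N-\tr\cR-\lambda^2\tr(\cQ\cR)\le(\theta+o(1))N.
\]
The left side is always at most $N$. Taking expectations gives $p_1\lambda\chi/(1+\lambda\chi)\le\theta+o(1)$, so $\chi=O(1/\lambda)$. By a union bound, $\max_e\cR_{ee}=O(1/\lambda)$ with high probability.

Condition on such $P$ and $w$, and put $x_f=\cR^{1/2}E_f$. The operators $Z_f=(1_{G_2}(f)-p_2)\,x_f\otimes x_f$ are independent and centered. They satisfy $\|Z_f\|_\op=O(1/\lambda)$ and $\sum_f\E Z_f^2\preceq O(1/\lambda)\cR\preceq O(1/\lambda)I$. By the matrix Bernstein inequality \cite[Theorem~1.4]{Tro}, we have $\|\sum_fZ_f\|_\op\le p_2/2$ except with probability $2Ne^{-c\lambda}=o(1)$. If $Y$ vanishes on $G_1\cup G_2$, then evaluating this operator at $\cR^{-1/2}Y$ gives
\[
p_2\|Y\|^2\le\frac{p_2}2\scp{Y,\cR^{-1}Y}=\frac{p_2}2\left(\|Y\|^2+\lambda^2\|\Pi Y\Pi\|^2\right).
\]
So $\|Y\|\le\lambda\|\Pi Y\Pi\|$. Hence there is a linear map $\cL$ of norm at most $\lambda$, independent of $G_3$, with $Y=\cL(\Pi Y\Pi)$ for all such $Y$. Lemma~\ref{lem:contraction} with $Q=G_3$ finishes the proof.
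\end{proof}

\section{Random Graphs}\label{sec:random}
Until Section~\ref{sec:nonsym}, let $\Gamma=K_n$, so that $\cE$ consists of the symmetric matrices with zero diagonal.

\begin{Thm}\label{thm:mle}
Fix $\alpha,p\in(0,1)$ and let $r/n\to\alpha$. Let $S$ be the sample covariance matrix of $r$ independent observations from $N(0,\Sigma)$, where $\Sigma$ is diagonal and positive definite. Let $G=G(n,p)$ be independent of $S$. With high probability, the following hold.
\begin{compactenum}[(a)]
\item If $p<\delta(\alpha)$, then $S$ has a positive definite completion.
\item If $p>\delta(\alpha)$, then $S$ has no positive semidefinite completion other than $S$.
\end{compactenum}
\end{Thm}

Neither conclusion is affected by rescaling the variables, so we assume $S=PP^t$. We apply Section~\ref{sec:general} twice, once to build a completion and once to build an obstruction. The two test matrices come from the decomposition of $g$ along a convex cone and its polar, which is why the two bounds meet. Let $s$ attain the minimum in \eqref{eq:delta}. The derivative at $0$ is negative, so $s>0$ and $s$ is a critical point. We abbreviate $\delta=\delta(\alpha)$.

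\begin{Lem}\label{lem:test}
For every small $\eps>0$ there are constants $L,R$ and random $U_1,U_2\in\cE$ with the following properties. Set
\[
\cK_1=\{Y\colon Y\succeq\eps\Pi-L(I-\Pi)\}\qquad\text{and}\qquad\cK_2=\cK(\eps\Pi-sI,R).
\]
Then $\E\dist(U_i,\cK_i)^2=O(1)$ for $i=1,2$, and
\[
\limsup\frac1n\E\|g-U_1\|^2\le1-\delta+O(\eps),\qquad\limsup\frac1n\E\|g-U_2\|^2\le\delta+O(\eps).
\]
\end{Lem}

\begin{proof}
Add independent $N(0,n/N)$ diagonal entries to $g$. The result $\tilde g$ is a matrix from the Gaussian orthogonal ensemble, and $\E\|\tilde g-g\|^2=O(1)$. On $\cA$, put
\[
\Omega_0=(s\Pi-\Pi\tilde g\Pi)_+\qquad\text{and}\qquad Y_0=\tilde g-sI+\Omega_0.
\]
Then $\Pi Y_0\Pi=(\Pi\tilde g\Pi-s\Pi)_+$ and $\scp{Y_0,\Omega_0}=0$. By Wigner's theorem, the spectrum of $\Pi\tilde g\Pi$ on the range of $\Pi$ follows the semicircle law of radius $2\sqrt{1-\alpha}$. So $\|Y_0\|^2/n$ converges to the expression in \eqref{eq:delta}, and $-2\tr Y_0/n$ converges to its derivative in $s$. Since $\scp{Y_0,\tilde g-Y_0}=s\tr Y_0$, we obtain, in probability and in mean,
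\[
\frac{\|Y_0\|^2}n\to\delta,\qquad\frac{\tr Y_0}n\to0,\qquad\frac{\tr\Omega_0}n\to s,\qquad\frac{\|\tilde g-Y_0\|^2}n\to1-\delta.
\]
Let $\cB\subset\cA$ be the event that $\|\tilde g\|_\op\le3$ and that both normalized traces are within $\eps$ of their limits. By Gaussian concentration, it fails with exponentially small probability. On $\cB$, let
\[
V_1=Y_0+2\eps\Pi-b_1(I-\Pi)\qquad\text{and}\qquad V_2=b_2(\Omega_0+2\eps\Pi)-sI,
\]
where $b_1=O(\eps)$ and $b_2=1+O(\eps)$ make the traces zero. Off $\cB$, let $V_1=V_2=0$.

Both matrices have bounded operator norm. On $\cB$ we have $\Pi V_1\Pi\succeq2\eps\Pi$, so a Schur complement shows that $V_1\in\cK_1$ for large $L$. Also $V_2\in\cK_2$ on $\cB$ for large $R$. Each $V_i$ is traceless and has an orthogonally invariant law, so the expected squared norm of its diagonal is $2\E\|V_i\|^2/(n+2)=O(1)$. Deleting the diagonals gives $U_1$ and $U_2$. They have the claimed properties, with $-g$ in place of $g$ in the case of $U_2$. Since $-\tilde g$ has the same law as $\tilde g$, we may construct $U_2$ from $-\tilde g$ instead.
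\end{proof}

Call $\Omega\in\sym$ a \emph{stress} if it vanishes on the non-edges of $G$ and $\Omega P=0$. By the separation theorem, $S$ has a positive definite completion if and only if there is no nonzero positive semidefinite stress, compare \cite[Proposition~1.5]{BS}. We show that a stress cannot be close to a matrix of small rank.

\begin{Lem}\label{lem:stress}
With high probability, every stress satisfies $\|\Omega\|\le n^{-1/2}(\log n)\|\Omega\|_*$.
\end{Lem}

\begin{proof}
The space $\ker P^t$ is uniformly distributed and has codimension $r\sim\alpha n$. By Kashin's theorem \cite{Kas}, there is $c>0$ such that with high probability all its vectors satisfy $\sum_i|x_i|\ge c\sqrt n\,\|x\|$. This applies to the rows and the columns of a stress. With Minkowski's inequality, we get
\[
\sum_{i,j}|\Omega_{ij}|\ge c\sqrt n\sum_i\Big(\sum_j\Omega_{ij}^2\Big)^{1/2}\ge c\sqrt n\,\Big(\sum_j\Big(\sum_i|\Omega_{ij}|\Big)^2\Big)^{1/2}\ge c^2n\|\Omega\|.
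\]
Apply Lemma~\ref{lem:contraction} to the orthogonal projection onto $\cE$ and the set of non-edges. Since $\sum_i|\Omega_{ii}|\le\|\Omega\|_*$, it bounds the left side by $2\sqrt{n\log n}\,\|\Omega\|_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mle}]
(a) Let $B=\eps\Pi-L(I-\Pi)$ and $\Phi=K\tr\varphi(U-B)$. For small $\eps$, Lemma~\ref{lem:test} allows us to apply Theorem~\ref{thm:escape} with $U^*=U_1$, where $Q$ is the set of non-edges and $q=1-p>1-\delta$. Let $Y$ arise from the maximizer $U$ by setting the entries on $G$ to zero. By \eqref{eq:phi}, we have $\E\|(Y-B)_-\|^2=O(n/K)$. So $\|(Y-B)_-\|\le\sqrt n\,K^{-1/4}$ with high probability.

Let $\Omega$ be a positive semidefinite stress. Since $Y$ vanishes on the diagonal and on $G$, and $\Omega=\Pi\Omega\Pi$ on $\cA$, Lemma~\ref{lem:stress} gives
\[
0=\scp{\Omega,Y}\ge\eps\tr\Omega-\sqrt n\,K^{-1/4}\|\Omega\|\ge\left(\eps-K^{-1/4}\log n\right)\tr\Omega.
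\]
Hence $\Omega=0$.

(b) For small $\eps$, Corollary~\ref{cor:interval} applies to $\cK_2$ with $U^*=U_2$ and $Q=G$. The resulting matrix $\Omega=\Delta+sI$ satisfies $\Omega=\Pi\Omega\Pi\succeq\eps\Pi$, and $|\Omega_e|\le n^{-1/2}K^{-1/8}$ on the non-edges.

Let $S+Y$ be a positive semidefinite completion. Then $Y\in\cE$ vanishes on $G$, and $\Pi Y\Pi\succeq0$. Since $p>\delta>\theta$, Proposition~\ref{prop:l1} gives
\[
\eps\|\Pi Y\Pi\|_*\le\scp{\Omega,Y}\le n^{-1/2}K^{-1/8}\|Y\|_1\le K^{-1/8}(\log n)^3\|\Pi Y\Pi\|_*.
\]
So $\Pi Y\Pi=0$, and then $Y=0$ by the same proposition.
\end{proof}

\begin{Cor}\label{cor:third}
The function $\delta$ is an increasing bijection of $(0,1)$. In the setting of Theorem~\ref{thm:mle}, let $r_n$ be the first sample size at which the maximum likelihood estimator exists. Then $r_n/n\to\delta^{-1}(p)$ in probability. Moreover, $\delta^{-1}(p)<1-\sqrt{1-p}$, and $\delta^{-1}(p)\sim p/6$ as $p\to0$.
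\end{Cor}

\begin{proof}
Let $x$ follow the semicircle law of radius $2\sqrt{1-\alpha}$. The derivative in $\alpha$ of the expression in \eqref{eq:delta} is
\[
2(1-\alpha)+s^2-\E(x-s)_+^2-\E[x(x-s)_+]\ge1-\alpha.
\]
So the continuous function $\delta$ is strictly increasing. The choices $s=0$ and $s=2$ show that $\delta(\alpha)<1$ and $\delta(\alpha)\le6\alpha$, and clearly $\delta(\alpha)>2\alpha-\alpha^2$. This proves that $\delta$ is a bijection and gives the stated inequality.

As $\alpha\to0$, the bound $\delta\le6\alpha$ forces the integral in \eqref{eq:delta} to tend to zero. So the minimizer is at least $2-o(1)$, and $\delta(\alpha)\sim6\alpha$. Finally, existence of the estimator persists when observations are added, so the claim on $r_n$ follows from Theorem~\ref{thm:mle}.
\end{proof}

\subsection{Non-symmetric Completion}\label{sec:nonsym}
Now let $\Gamma=K_{n_1,n_2}$. Then $\cE$ is the space of dilations of $n_1\times n_2$ matrices, and dilation doubles the nuclear norm.

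\begin{Thm}\label{thm:nuclear}
Fix $p,\rho\in(0,1)$ and $\beta\in(0,1]$, and let $n_1/n_2\to\beta$ and $r/n_1\to\rho$. Let $M$ be a random $n_1\times n_2$ matrix of rank $r$ whose law is invariant under left and right multiplication by orthogonal matrices. Reveal each entry with probability $p$, independently of the other entries and of $M$. With high probability, the following hold.
\begin{compactenum}[(a)]
\item If $p>\delta(\rho,\beta)$, then $M$ is the unique completion of least nuclear norm.
\item If $p<\delta(\rho,\beta)$, then some completion has smaller nuclear norm than $M$.
\end{compactenum}
\end{Thm}

\begin{proof}
Let $G$ be the set of revealed entries. We identify $M$ with its dilation, and let $H$ be the dilation of $\pol(P_1)\pol(P_2)^t$. This is a tame equivariant function of $P$. By invariance, we can couple $M$ and $P$ so that $H=\operatorname{sign}(M)$ on $\cA$. There $\Pi=I-H^2$ and $\|H\|^2=2r$. The one-sided derivative of the nuclear norm in the direction $Y$, at $M$ as well as at any positive multiple of $H$, is
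\[
D(Y)=\scp{H,Y}+\|\Pi Y\Pi\|_*.
\]
By convexity, we must show in (a) that $D(Y)>0$ for every nonzero $Y\in\cE$ vanishing on $G$. In (b) we must find such a $Y$ with $D(Y)<0$.

For $s\ge0$, let $C_s$ arise from $\Pi g\Pi$ by truncating the eigenvalues to $[-s,s]$. It lies in $\cE$ because truncation is an odd function. Put $\Omega_0=sH+C_s$ and $Y_0=g-\Omega_0$. If $x_i$ are the eigenvalues of $\Pi g\Pi$, then on $\cA$
\[
\|Y_0\|^2=\|g-\Pi g\Pi\|^2-2s\scp{H,g}+2rs^2+\sum_i(|x_i|-s)_+^2.
\]
By the Marchenko--Pastur theorem, $\|Y_0\|^2/n$ converges to the expression in \eqref{eq:delta2}, with $\tau$ a constant multiple of $s$. Let $s>0$ be the minimizer and write $\delta=\delta(\rho,\beta)$. Vanishing of the derivative in $s$ says that $\|\Pi Y_0\Pi\|_*=2rs+o(n)$. Also $\scp{H,Y_0}=-2rs+o(n)$ and $\scp{\Omega_0,Y_0}=sD(Y_0)$. So, in probability and in mean,
\[
\frac{\|g-\Omega_0\|^2}n\to\delta,\qquad\frac{D(Y_0)}n\to0,\qquad\frac{\|g-Y_0\|^2}n\to1-\delta.
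\]

(a) Let $\eps>0$ be small, $A=(s+\eps)H-s\Pi$ and $R=2s$. On $\cA$, the matrix $U^*=\Omega_0+\eps H$ lies in $\cK(A,R)$. Off $\cA$, put $U^*=0$. Corollary~\ref{cor:interval} with $Q=G$ yields a matrix
\[
\Delta=(s+\eps)H+C,\qquad C=\Pi C\Pi,\quad\|C\|_\op\le s,
\]
with $|\Delta_e|\le n^{-1/2}K^{-1/8}$ for $e\notin G$. Let $Y\in\cE$ be nonzero and vanish on $G$. Since $p>\delta>\theta$, Proposition~\ref{prop:l1} shows that $\Pi Y\Pi\ne0$ and $|\scp{\Delta,Y}|\le o(1)\|\Pi Y\Pi\|_*$. Therefore
\[
(s+\eps)D(Y)=\scp{\Delta,Y}-\scp{C,\Pi Y\Pi}+(s+\eps)\|\Pi Y\Pi\|_*\ge(\eps-o(1))\|\Pi Y\Pi\|_*>0.
\]

(b) On $\cA$, if $\|U\|_\op=O(1)$ and $L$ is large, then
\begin{equation}\label{eq:expand}
\|LH+U\|_*=2rL+D(U)+O(n/L).
\end{equation}
Indeed, split $U$ into blocks along the three eigenspaces of $H$. There is a skew-symmetric $Z$ with $\|Z\|_\op=O(1/L)$ such that $[Z,LH]$ cancels the off-diagonal blocks. Conjugation by $e^Z$ then turns $LH+U$ into its block diagonal part, up to an error of operator norm $O(1/L)$. This proves \eqref{eq:expand}.

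Let $\eps>0$ be small, and let $\cB\subset\cA$ be the event that $\|g\|_\op$ is below a large constant and $D(Y_0)\le r\eps/2$. By Gaussian concentration, it fails with exponentially small probability. Put $U^*=Y_0-\eps H$ on $\cB$ and $U^*=0$ otherwise. Since $D(Y_0-\eps H)=D(Y_0)-2r\eps$, equation \eqref{eq:expand} gives a constant $L$ with $\|LH+U^*\|_*\le2rL-r\eps$ on $\cB$.

Let $\varrho(x)=\sqrt{x^2+K^{-2}}$. Fix a smooth convex function $\psi$ with bounded derivatives that vanishes on $[0,\infty)$ and is positive elsewhere. Define
\[
m(U,P)=\frac1n\left(2rL-\frac{r\eps}2-\tr\varrho(LH+U)\right)\qquad\text{and}\qquad\Phi=Kn\,\psi(m).
\]
Then $\Phi$ is convex in $U$, because $m$ is concave and $\psi$ is nonincreasing. Its gradient is the projection to $\cE$ of $-K\psi'(m)\varrho'(LH+U)$. The first two derivatives of $m$ are $\lesssim n^{-1/2}$, while $\varrho'(LH+U)$ is tame and has norm at most $\sqrt n$. So the gradient is tame and $\Phi$ is a penalty. As $|x|\le\varrho(x)\le|x|+1/K$, we have $\Phi(U^*,P)=0$ on $\cB$, and hence $\E\,\Phi(U^*,P)=o(n)$.

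For small $\eps$, Theorem~\ref{thm:escape} applies with $Q$ the set of hidden entries, of density $1-p>1-\delta$. Its maximizer satisfies $\E\psi(m)=O(1/K)$. So $\|LH+U\|_*\le2rL-r\eps/4$ with high probability. Let $Y$ arise from $U$ by setting the entries on $G$ to zero. Then $\|Y-U\|_*\le\sqrt n\,\|Y-U\|=o(n)$ with high probability. Thus $\|LH+Y\|_*<\|LH\|_*$, which implies $D(Y)<0$.
\end{proof}

\end{document}
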